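# Near-neighbor lower bounds from planted cell sampling and complex noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang and Yin proved that error-free approximate near neighbor search among $n$ points of the $d$-dimensional Hamming cube needs $\Omega(d)$ cell probes with linear space. We strengthen this theorem, and its later improvement by Yin, in three ways.

1. We allow two-sided error. The $\Omega(d)$ bound holds for Monte Carlo $(1+\varepsilon)$-approximation in dimension $d=\Theta(\varepsilon^{-2}\log n)$, and for Monte Carlo exact search.
2. For certificates with approximation $\gamma$, we raise the numerator of the bound from $d/\gamma^2$ to $d/\gamma^2+\sqrt{d\log n}/\gamma$.
3. Our bounds hold even when the raw points are stored free of charge. With an $O(n\log n)$-bit index they reach $\Omega(d^2/\log n)$.

## 1. Introduction

### 1.1 Problem and model

A database is a tuple $Y=(y_1,\dots,y_n)$ of points in $\{\pm1\}^d$. A query $x$ is *near* if some $y_i$ is within Hamming distance $\lambda$ of it. It is *far* if every $y_i$ is at distance greater than $\gamma\lambda$. The problem $(\gamma,\lambda)$-ANN is to distinguish these cases. The case $\gamma=1$ is exact search.

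The memory has $s$ *index cells* of $w$ bits, which may depend arbitrarily on $Y$. It also has $n$ *data cells*, named $1,\dots,n$, where cell $i$ holds $y_i$. Data cells do not count toward the space. A probe reads one cell of either kind. The usual cell-probe model is the special case in which data cells are never read, so our lower bounds apply to it.

- A **Monte Carlo scheme with miss probability $\delta$** makes at most $t$ adaptive probes. Preprocessing and queries share a random seed. Each near query is answered "far" with probability at most $\delta$. Each far query is answered "near" with probability at most $1/3$.
- A deterministic encoding has **$t$-cell certificates** if, for every $Y$ and every far $x$, there is a set $P(x,Y)$ of at most $t$ cells such that $x$ is not near for any database that agrees with $Y$ on these cells. The certificates of [WY14] have this property.

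### 1.2 Previous results

Wang and Yin [WY14] proved $t=\Omega\big(d/(\gamma^3\log\frac{sw\gamma^3}{nd})\big)$ for certificates. The best error-free bound is due to Yin [Yin16]. For deterministic and Las Vegas schemes with $d,w\le n^{o(1)}$, it is
$$t=\Omega\left(\frac{d}{\gamma^2\log\frac{sw\gamma^2}{nd}}\right).$$

The known bounds with two-sided error are weaker:

- Panigrahy, Talwar and Wieder [PTW08, PTW10] showed that space $n^{1+\Omega(1/(\gamma t))}$ is necessary. For constant $\gamma$ and near-linear space they obtain $t=\Omega(\log n/\log\log n)$.
- For $\gamma=1+\varepsilon$, Andoni, Indyk and Pătraşcu [AIP06] showed that space $n^{\Omega(1/(\varepsilon^2t))}$ is necessary; see also [PTW10]. Even with linear space this gives only $t=\Omega(\varepsilon^{-2})$.
- For exact search with near-linear space, Pătraşcu and Thorup [PT09], building on [BR02], proved $t=\Omega(d/\log d)$.
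- Sharp space exponents are known for one probe, and for two probes with small words [ALRW17].

### 1.3 New results

Throughout, $n$ is sufficiently large and
$$256\ln n\le d\le n^{1/10},\qquad 1\le w\le n^{1/10},\qquad S=\max\{sw,n\}.$$
The constants implied in the theorems are absolute, and $\ln(1/0)=\infty$. Both theorems have the form
$$t=\Omega\left(\frac{\Lambda}{\ln\left(1+\frac{S}{n\Lambda}\right)}\right).\tag{1}$$

**Theorem 1 (two-sided error).** For all $\gamma\ge1$ and $0\le\delta\le1/3$ there is a $\lambda$ such that every Monte Carlo scheme for $(\gamma,\lambda)$-ANN with miss probability $\delta$ satisfies (1) with
$$\Lambda=\begin{cases}\min\left\{d,\ \varepsilon^{-2}\ln(n/\delta)\right\}&\text{if }\gamma=1+\varepsilon\le2,\\[4pt] \dfrac{\ln n}{\gamma}+\min\left\{\dfrac{\ln(1/\delta)}{\gamma},\ \dfrac d{\gamma^2}\right\}&\text{if }\gamma>2.\end{cases}$$
For $\varepsilon=0$ this means $\Lambda=d$.

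**Theorem 2 (certificates).** For every $\gamma\ge1$ there is a $\lambda$ such that $t$-cell certificates for $(\gamma,\lambda)$-ANN satisfy (1) with
$$\Lambda=\frac d{\gamma^2}+\frac{\sqrt{d\ln n}}{\gamma}.$$

The table compares lower bounds on $t$, up to constants. The first four rows are in the usual cell-probe model with linear space $sw=O(nd)$.

| Setting | Previous | This paper |
|---|---|---|
| Error $1/3$, constant $\gamma$, $d=\Theta(\log n)$ | $\log n/\log\log n$ | $\log n$ |
| Error $1/3$, $\gamma=1+\varepsilon$, $d=\Theta(\varepsilon^{-2}\log n)$ | $\varepsilon^{-2}+\log n/\log d$ | $\varepsilon^{-2}\log n$ |
| Error $1/3$, exact search | $d/\log d$ | $d$ |
| Certificates, $\gamma\ge2$, $d=\Theta(\log n)$ | $d/(\gamma^2\log\gamma)$, by Yin's method | $d/(\gamma\log\gamma)$ |
| Certificates, constant $\gamma$, raw points plus $O(n\log n)$ bits | $d$ | $d^2/\log n$ |

In our range of $d$, the case $\delta=0$ of Theorem 1 contains Yin's bound. Stop a Las Vegas scheme after three times its expected cost and answer "near". Our proof uses the false-positive guarantee only on average over uniform inputs, so this covers his average-case statement too.

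### 1.4 Method and credit

We use cell sampling [PTW10, Lar12], adding to the sample the probe sets of $\sqrt n$ random queries. A truncated probability of answering "far" is then a polynomial in the correlation between a query and a data point.

Beckner's inequality for *imaginary* noise bounds this polynomial in a complex disc. The planted queries control its low-degree part. Together these facts prevent it from falling as quickly as correctness requires.

Several ingredients have precedents:

- Planting a set in a random sample appears in the proof of the spread lemma in [MNSZ22].
- The quantity $V$ in Lemma 7 is the squared norm of a low-degree likelihood ratio [KWB19].
- Lemma 5 was motivated by the squared-correlation information bound of [HLPS19].
- The proof of Theorem 2 combines hypercontractivity for rarely probed cells, as in [PTW08], with the Chebyshev method for graph diameters [CFM94].
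- Storing the input for free is the systematic model; see [GM07, CKL18].

## 2. Standard tools

Let $X=\{\pm1\}^m$ with uniform measure $\mu$. Norms and densities are relative to $\mu$. Write $x^J=\prod_{j\in J}x_j$, and for $\zeta\in\mathbb C$ put
$$L_\zeta(x,y)=\prod_{j=1}^m(1+\zeta x_jy_j),\qquad \langle F,G\rangle_\zeta=\mathbb E_{x,y\sim\mu}F(x)G(y)L_\zeta(x,y)=\sum_J\zeta^{|J|}\widehat F(J)\widehat G(J).$$
For real $\sigma\in[-1,1]$, $L_\sigma$ is the density of a pair in which $y$ is uniform and $x$ is obtained by flipping each bit of $y$ independently with probability $(1-\sigma)/2$. We write $\mathbf i=\sqrt{-1}$.

**(T1) Beckner's inequality** [Bec75]. For real $|\theta|\le1$,
$$|\langle F,G\rangle_{\mathbf i\theta}|\le\|F\|_{1+\theta^2}\|G\|_{1+\theta^2}.$$
This is the dual form of the statement that the noise operator with parameter $\pm\mathbf i\sqrt{q-1}$ is a contraction from $L^q(X)$ to $L^{q/(q-1)}(X)$ for $1<q\le2$.

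**(T2) Small-set expansion** [OD14, Ch. 9]. For $A\subseteq X$, $\langle1_A,1_A\rangle_{1/3}\le\mu(A)^{3/2}$.

**(T3) Concentration.** If $A,C\subseteq X$ are at distance at least $\lambda$, then $\mu(A)\mu(C)\le e^{-\lambda^2/m}$. This follows by applying McDiarmid's inequality to both tails of $\operatorname{dist}(\cdot,A)$.

**(T4) Two-constants theorem** [Ran95, Ch. 4]. Let $0<r<1$. If a polynomial satisfies $|\phi|\le1$ on the unit disc and $|\phi|\le\eta\le1$ on $[r,1]$, then $|\phi(0)|\le\eta^{(1-r)/\pi}$. Indeed, the harmonic measure of the slit $[r,1]$ seen from $0$ is $\frac2\pi\arcsin\frac{1-r}{1+r}\ge\frac{1-r}\pi$.

## 3. The sample

In both theorems $\Lambda\le2d$. Since $S\ge n$, the fraction in (1) is at most $\Lambda(1+\Lambda)$. We may therefore assume $t\le\Lambda(1+\Lambda)$.

We may also assume $\Lambda\ge\Lambda_0$ for a large absolute constant $\Lambda_0$. Otherwise take $\lambda=0$ and use the trivial bound $t\ge1$.

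For a constant $c\in(0,1]$ to be chosen, define
$$p=\frac1{1+S/(cn\Lambda)},\quad \nu=1-p,\quad a=t\ln\frac1p,\quad b=c\Lambda+a+1,\quad K=\lceil\sqrt n\rceil.$$
Then $\nu\ge1/(1+\Lambda)$, and uniformly in $c$,
$$pS=c\Lambda\nu n,\qquad \nu n=\Omega(n^{0.9}),\qquad Ktw=O(n^{0.8})=o(\nu n).\tag{2}$$

**It suffices to prove $b\ge c_1\Lambda$ for an absolute constant $c_1\in(0,1]$ independent of $c$.** Taking $c=c_1/3$ and $\Lambda_0\ge3/c_1$ then gives $a\ge c_1\Lambda/3$. Since $\ln(1/p)\le c^{-1}\ln(1+S/(n\Lambda))$, this proves (1).

We restrict points and queries to a subcube $X=\{\pm1\}^m$, where $m\le d$, and take $Y$ uniform in $X^n$. Fix the seed, if there is one.

Let $W_0$ contain each cell, of either kind, independently with probability $p$. Write $\omega(W')=\Pr[W_0=W']$. Let $U$ be a random set of at most $Kt$ cells, with $(Y,U)$ independent of $W_0$. Put $W=W_0\cup U$, so that
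$$\Pr[W=W'\mid Y,U]=\omega(W')\,p^{-|U|}\,1[U\subseteq W'].\tag{3}$$

The *view* $\Pi$ consists of $W$ and the contents of its cells. Let $g_{\pi,i}$ be the density of $y_i$ given $\Pi=\pi$. For a density $g$, let $\operatorname{Ent}(g)=\mathbb E_\mu[g\ln g]\ge0$. The letter $i$ always ranges over $[n]$.

**Lemma 3.** $\displaystyle\mathbb E\sum_{i\notin W}\operatorname{Ent}(g_{\Pi,i})\le\nu nb$.

*Proof.* Define a reference distribution $\mathcal R$ on views by drawing a set from $\omega$ and filling its cells with uniform bits, $m$ bits for each data cell. By (3),
$$I(Y;\Pi)\le\mathbb E\ln\frac{\Pr[\Pi\mid Y]}{\mathcal R(\Pi)}\le Ka+w(ps+Kt)+m\ln2\cdot\mathbb E|W\cap[n]|.$$
The $y_i$ are independent, so
$$I(Y;\Pi)\ge\sum_iI(y_i;\Pi)=\mathbb E\sum_i\operatorname{Ent}(g_{\Pi,i}).$$
Each $i\in W$ contributes exactly $m\ln2$ to the last sum. Cancel these terms. What remains is at most $Ka+pS+Ktw$, which is at most $\nu nb$ by (2). ∎

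## 4. Proof of Theorem 1

The seed stays fixed until §4.4. Let $P(x,Y)$ be the set of cells probed on query $x$. Let $f_Y(x)$ be $1$ if the answer is "far" and $0$ otherwise.

Draw queries $x_1,\dots,x_K$ uniformly from $X$, independently of each other and of $(Y,W_0)$. Use the sample of Section 3 with
$$U=\bigcup_{\ell=1}^KP(x_\ell,Y).$$

### 4.1 What the view reveals about a query

Let $h_\pi$ be the density of $x_1$ given $\Pi=\pi$.

**Lemma 4.** Given $\Pi$, the query $x_1$ is independent of $Y$, and $f_Y(x_1)$ is a function of $(\Pi,x_1)$. For every $i$ and every $0\le\beta\le1$,
$$\mathbb E\big[1[i\notin W]\,h_\Pi(x_1)^\beta\ \big|\ Y,x_1\big]\le\nu e^{2a\beta}.\tag{4}$$

*Proof.* Let $\pi$ be a view with cell set $W'$. Let $A_\pi$ be the set of queries whose execution on the contents in $\pi$ never leaves $W'$. For these queries, $\pi$ determines the probe set and the answer. In particular, for $\bar x\in A_\pi^K$ it determines the union $U_\pi(\bar x)$ of their probe sets. By (3),
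$$\Pr[\Pi=\pi\mid Y,\bar x]=1[Y\text{ is consistent with }\pi]\cdot\omega(W')\cdot1[\bar x\in A_\pi^K]\,p^{-|U_\pi(\bar x)|}.$$
This is a function of $Y$ times a function of $\bar x$, which proves the conditional independence.

Changing $x_1$ within $A_\pi$ changes $|U_\pi(\bar x)|$ by at most $t$. So any two values of $h_\pi$ on $A_\pi$ are within a factor $p^{-t}=e^a$. Hence $h_\pi\le e^a/\mu(A_\pi)$.

Now fix $Y$ and $x_1$, and write $A(W')=\{x:P(x,Y)\subseteq W'\}$. Thus $A_\Pi=A(W)$. Let $W_2=W_0\cup P(x_2,Y)$, a subset of $W$. As in (3),
$$\Pr[W_2=W'\mid Y,x_1]\le\omega(W')\,e^a\,\mu(A(W')).$$
Therefore
$$\mathbb E\left[\frac{1[i\notin W]}{\mu(A(W))}\,\middle|\,Y,x_1\right]\le\mathbb E\left[\frac{1[i\notin W_2]}{\mu(A(W_2))}\,\middle|\,Y,x_1\right]\le e^a\sum_{W'\not\ni i}\omega(W')=\nu e^a.$$
This proves (4) for $\beta=1$. The case $\beta=0$ follows from $W\supseteq W_0$. Hölder's inequality gives the intermediate values. ∎

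### 4.2 A polynomial with bounded growth

We first extend Beckner's inequality away from the imaginary axis.

**Lemma 5.** Let $\zeta=\sigma+\mathbf i\theta$ with $|\zeta|\le1/2$, and put $\beta=\theta^2/(1-|\sigma|)^2$, so that $\beta\le4|\zeta|^2\le1$. For all $F,G\ge0$,
$$|\langle F,G\rangle_\zeta|^{1+\beta}\le\langle F^{1+\beta},G^{1+\beta}\rangle_\sigma.$$

*Proof.* Replacing $G(y)$ by $G(-y)$ if necessary, assume $\sigma\ge0$. Put $\theta'=\theta/(1-\sigma)$. In one coordinate,
$$1+\zeta xy=\sigma(1+xy)+(1-\sigma)(1+\mathbf i\theta'xy).$$
Choose $J\subseteq[m]$ by including each coordinate independently with probability $\sigma$. Choose $z\in\{\pm1\}^J$ uniformly. Let $F_z,G_z$ be the restrictions that set the coordinates in $J$ to $z$. Expanding the product gives
$$\langle F,G\rangle_\zeta=\mathbb E_{J,z}\langle F_z,G_z\rangle_{\mathbf i\theta'}.$$
By Jensen's inequality and (T1),
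$$|\langle F,G\rangle_\zeta|^{1+\beta}\le\mathbb E_{J,z}\big[\mathbb E F_z^{1+\beta}\cdot\mathbb E G_z^{1+\beta}\big].$$
The same expansion with $\theta=0$ identifies the right side as $\langle F^{1+\beta},G^{1+\beta}\rangle_\sigma$. ∎

Next we discard the points about which the view reveals too much. Define
$$B=200(b+1),\qquad M=B+2a\le402b,$$
$$\xi_i=\frac{1[i\notin W_0]}\nu,\qquad \chi_i=1\big[i\notin W\text{ and }g_{\Pi,i}(y_i)\le e^B\big].$$
Each $\xi_i$ has mean one and is independent of $(Y,\bar x)$. Also $\xi_i\chi_i=\chi_i/\nu$.

Since $g\ln g\ge-1$ pointwise, a density $g$ gives probability at most $(\operatorname{Ent}(g)+1)/B$ to the set $\{g>e^B\}$. Lemma 3 and (2) therefore give
$$\mathbb E\,\frac1n\sum_i\xi_i(1-\chi_i)\le\frac{Kt}{\nu n}+\frac{b+1}B\le\frac1{100}.\tag{5}$$

The central object is the polynomial
$$\psi(\zeta)=\mathbb E\,\frac1n\sum_i\xi_i\chi_i\,f_Y(x_1)\,L_\zeta(x_1,y_i).$$
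Write $\psi_{\le k}$ for its part of degree at most $k$.

**Lemma 6.**

(a) For $|\zeta|\le1$, we have $|\psi(\zeta)|\le\exp(4|\zeta|^2M)$.

(b) For $0<\rho<1$ and every integer $k\ge0$,
$$|\psi(\rho)-\psi_{\le k}(\rho)|\le\exp\big(16\rho^2M-(1-\rho)k/2\big).$$

*Proof.* Let $F_\pi(x)$ equal $h_\pi(x)$ if the answer to $x$ determined by $\pi$ is "far", and $0$ otherwise. Put
$$G_{\pi,i}=g_{\pi,i}\,1[g_{\pi,i}\le e^B],\qquad \tau(\pi,i)=\frac{\Pr[\Pi=\pi,\ i\notin W]}{\nu n}.$$
The weights $\tau$ sum to at most one. By Lemma 4,
$$\psi(\zeta)=\sum_{\pi,i}\tau(\pi,i)\,\langle F_\pi,G_{\pi,i}\rangle_\zeta.$$

Suppose $|\zeta|\le1/2$, and take $\sigma,\beta$ as in Lemma 5. Jensen's inequality, Lemma 5 and conditional independence give
$$\begin{aligned}|\psi(\zeta)|^{1+\beta}&\le e^{\beta B}\sum_{\pi,i}\tau(\pi,i)\,\langle h_\pi^{1+\beta},g_{\pi,i}\rangle_\sigma\\&=\frac{e^{\beta B}}{\nu n}\sum_i\mathbb E\big[1[i\notin W]\,h_\Pi(x_1)^\beta L_\sigma(x_1,y_i)\big]\ \le\ e^{\beta M}.\end{aligned}$$
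The last step uses (4), $L_\sigma\ge0$ and $\mathbb EL_\sigma(x_1,y_i)=1$. This proves (a) for $|\zeta|\le1/2$.

By (4) with $\beta=1$, we have $\sum\tau\|F_\pi\|_2^2\le e^{2a}$. Also $\|G_{\pi,i}\|_2^2\le e^B$. Cauchy–Schwarz and Parseval now show that the coefficients of $\psi$ satisfy
$$\sum_j|\psi_j|\le\sum_{\pi,i}\tau(\pi,i)\,\|F_\pi\|_2\|G_{\pi,i}\|_2\le e^{M/2}.$$
This proves (a) for $1/2<|\zeta|\le1$. It also bounds the left side of (b) by $\rho^ke^{M/2}$, which proves (b) for $\rho>1/2$.

For $\rho\le1/2$, use (a) and Cauchy's estimate on the circle of radius $2\rho$. This gives $|\psi_j|\rho^j\le2^{-j}e^{16\rho^2M}$. Summing over $j>k$ proves (b). ∎

### 4.3 The low-degree part stays large

Let $\bar f=\mathbb Ef_Y(x_1)$.

**Lemma 7.** We have $\psi(0)\ge\bar f-0.01$. If $0<\rho<1$, $\rho^2m\le150\ln n$ and $k=\lfloor(\ln n)/50\rfloor$, then
$$\psi_{\le k}(\rho)\ge\bar f-0.1-o(1),$$
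where the $o(1)$ term depends only on $n$.

*Proof.* The first claim follows from (5) and $\mathbb E[\xi_if_Y(x_1)]=\bar f$.

For the second, define
$$v(y)=\big(\rho^{|J|}y^J\big)_{|J|\le k},\qquad \kappa(x,y)=\sum_{|J|\le k}\rho^{|J|}x^Jy^J.$$
For every $y$, both $|v(y)|^2$ and $\mathbb E_x\kappa(x,y)^2$ equal
$$V=\sum_{j\le k}\binom mj\rho^{2j}\le e^{8k}(1+e^{-8}\rho^2)^m\le n^{0.16+0.051}\le n^{1/4}.$$
Let $\mathbf f_Y=(\widehat{f_Y}(J))_{|J|\le k}$, a vector of length at most one. Put
$$u_i=\mathbf f_Y\cdot v(y_i)=\mathbb E_x[f_Y(x)\kappa(x,y_i)].$$

The view, and hence $\chi_i$, is invariant under permutations of $x_1,\dots,x_K$. Therefore
$$\psi_{\le k}(\rho)=\mathbb E\,\frac1n\sum_i\xi_i\chi_iZ_i,\qquad\text{where } Z_i=\frac1K\sum_{\ell=1}^Kf_Y(x_\ell)\kappa(x_\ell,y_i).$$
Given $(Y,W_0)$, the variable $Z_i$ has mean $u_i$ and variance at most $V/K$. Using only $0\le\chi_i\le1$, we obtain
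$$\psi_{\le k}(\rho)\ge\mathbb E\,\frac1n\sum_i\xi_i\chi_iu_i-\sqrt{V/K}.\tag{6}$$

The vectors $\xi_iv(y_i)$ are independent, and their mean is the unit vector $\mathbf e_\emptyset$. The matrices $\xi_iv(y_i)v(y_i)^{\mathsf T}$ are independent, with mean $\Sigma=\operatorname{diag}(\rho^{2|J|})\preceq I$. Computing second moments gives
$$\mathbb E\Big|\frac1n\sum_i\xi_iv(y_i)-\mathbf e_\emptyset\Big|\le\sqrt{\frac V{\nu n}},\qquad \mathbb E\Big\|\frac1n\sum_i\xi_iv(y_i)v(y_i)^{\mathsf T}-\Sigma\Big\|_{\rm Frob}\le\frac V{\sqrt{\nu n}}.$$
Both bounds are $o(1)$ by (2). They are norm bounds, so we may test them against $\mathbf f_Y$ even though it depends on $Y$. This yields
$$\mathbb E\,\frac1n\sum_i\xi_iu_i\ge\bar f-o(1),\qquad \mathbb E\,\frac1n\sum_i\xi_iu_i^2\le1+o(1).$$
By Cauchy–Schwarz and (5),
$$\Big|\mathbb E\,\frac1n\sum_i\xi_i(1-\chi_i)u_i\Big|\le0.1+o(1).$$
Substituting into (6) completes the proof. ∎

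### 4.4 The hard instances

Now average $\psi$ and $\bar f$ over the seed. Lemmas 6 and 7 remain true for these averages. Put
$$\alpha=1-\frac1\gamma,\qquad Q_1=\frac{\ln n}\gamma,\qquad Q_2=\frac1\gamma\min\Big\{\ln\frac1\delta,\ \frac{\alpha^2d}\gamma\Big\}.$$

If $\alpha^2d<64\ln n$, first increase $\gamma$ until equality holds, keeping $\Lambda$ unchanged. This only makes the problem easier. The new $\gamma$ is at most $2$, because $d\ge256\ln n$.

In all cases,
$$Q_1+Q_2\ge\alpha^2\Lambda/128.\tag{7}$$
If $\gamma$ was increased, this holds because $Q_1\ge\alpha^2d/128$ and $\Lambda\le d$. Otherwise it follows from the definition of $\Lambda$, using $\alpha\le\varepsilon$ when $\gamma\le2$ and $\alpha\le1$ when $\gamma>2$.

We may take $Q_1+Q_2$ larger than any fixed constant. If $\gamma\le2$, then $Q_1\ge(\ln n)/2$. If $\gamma>2$, then (7) gives $Q_1+Q_2\ge\Lambda_0/512$.

Choose
$$m=\begin{cases}\lceil64\alpha^{-2}\ln n\rceil&\text{if }Q_1\ge Q_2,\\ d&\text{if }Q_1<Q_2,\end{cases}\qquad \lambda=\frac m{2\gamma}\Big(1-\frac\alpha4\Big),\qquad \rho=1-\frac{1-\alpha/2}\gamma.$$
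Then $m\le d$, $\alpha^2m\ge64\ln n$, $0<\rho\le3\alpha/2$ and $1-\rho\ge1/(2\gamma)$.

By Hoeffding's inequality, a uniform query fails to be far with probability at most $ne^{-\alpha^2m/32}\le1/n$. Hence $\bar f\ge2/3-1/n$.

For $\sigma\in[\rho,1]$, the distance of a pair drawn from $L_\sigma$ is binomial with mean at most $m(1-\rho)/2$. This bound on the mean is at least $m/(4\gamma)$, and $\lambda$ exceeds it by a factor of at least $1+\alpha/4$. Dropping $\chi_i$ from the definition of $\psi$, then applying Chernoff's bound and the miss guarantee, gives
$$0\le\psi(\sigma)\le\frac1n\sum_i\mathbb E[f_Y(x_1)L_\sigma(x_1,y_i)]\le\delta':=\delta+e^{-\alpha^2m/(192\gamma)}\quad(\rho\le\sigma\le1).\tag{8}$$

**Case $Q_1\ge Q_2$.** Here $\rho^2m\le150\ln n$, so Lemma 7 gives $\psi_{\le k}(\rho)\ge0.55$ for $k=\lfloor(\ln n)/50\rfloor$. By (8), $\psi(\rho)\le1/3+e^{-Q_1/3}\le0.35$. Lemma 6(b) then gives
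$$0.2\le\exp\big(36\alpha^2M-k/(4\gamma)\big),\qquad\text{so}\qquad36\alpha^2M\ge Q_1/200-2.$$

**Case $Q_1<Q_2$.** Here $\gamma^{-1}\ln(1/\delta')\ge Q_2/192-\ln2>0$. Let $R=\min\{1,2\rho\}$ and $r=\rho/R$, so that $1-r\ge1/(2\gamma)$. By Lemma 6(a) and (8), fact (T4) applies to $\phi(z)=e^{-16\rho^2M}\psi(Rz)$ with $\eta=\delta'$. Together with Lemma 7, it gives
$$\tfrac12\le\psi(0)\le e^{36\alpha^2M}(\delta')^{1/(2\pi\gamma)},\qquad\text{so}\qquad36\alpha^2M\ge Q_2/1250-1.$$

In either case $\alpha^2M=\Omega(Q_1+Q_2)$. By (7), $M=\Omega(\Lambda)$. Since $M\le402b$, we have $b=\Omega(\Lambda)$ with a constant independent of $c$. Theorem 1 follows. ∎

## 5. Proof of Theorem 2

Take $m=d$ and $\lambda=\lfloor d/(4\gamma)\rfloor$. Since $\Lambda_0\le\Lambda\le2d/\gamma$, we have $\lambda\ge d/(8\gamma)$. For every $Y$, the queries that are not far have measure at most $ne^{-d/8}\le1/n$. Fix a certificate $P(x,Y)$ for each far query.

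Let $C_\pi$ be the set of points that occur in some database consistent with the view $\pi$. Let
$$A=\{x:\ x\text{ is far for }Y\text{ and }P(x,Y)\subseteq W\}.$$
By the definition of certificates, every point of $A$ is at distance greater than $\lambda$ from every point of $C_\Pi$.

For any choice of $U$ allowed in Section 3,
$$\Pr[\mu(C_\Pi)\le e^{-H}]\ge\tfrac12\quad\Longrightarrow\quad H\le8b.\tag{9}$$
Indeed, $g_{\pi,i}$ is supported on $C_\pi$, so $\operatorname{Ent}(g_{\pi,i})\ge\ln(1/\mu(C_\pi))$. By (2) and Chernoff's bound, with probability at least $3/4$ at least $\nu n/2$ data cells lie outside $W$. The expectation in Lemma 3 is therefore at least $\nu nH/8$.

### Case 1: $d/\gamma^2\ge\ln n$

Here $\Lambda\le2d/\gamma^2$. We adapt the isoperimetric argument of [Yin16] to our sample.

Let $U$ be the certificate of a uniformly random far query. For fixed $Y$, write $A(W')$ for the value of $A$ when $W=W'$. By (3),
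$$\Pr[W=W'\mid Y]\le2e^a\,\omega(W')\,\mu(A(W')).$$
Hence $\mathbb E[1/\mu(A)]\le2e^a$, and $\mu(A)\ge e^{-a}/4$ with probability at least $1/2$. By (T3) and (9),
$$\lambda^2/d-a-\ln4\le8b.$$
Since $\lambda^2/d\ge\Lambda/128$ and $b\ge a+1$, we get $b=\Omega(\Lambda)$.

### Case 2: $d/\gamma^2<\ln n$

Here $\Lambda\le2\sqrt{d\ln n}/\gamma\le2\ln n$, so $t=O(\ln^2n)$.

Fix $Y$, and let $f$ be the indicator of its far queries. For a cell $j$, let $A_j$ be the set of far queries whose certificate contains $j$. Then $\sum_j\mu(A_j)\le t$. Choose
$$U=\{j:\mu(A_j)>1/K\},$$
which has at most $Kt$ elements.

For far $x$, put $P'(x)=P(x,Y)\setminus U$ and
$$F(x)=p^{-|P'(x)|}\,1[P'(x)\subseteq W_0].$$
Set $F=0$ elsewhere. Then $F$ is supported on $A$, and $\mathbb E_{W_0}F=f$. Let $D=F-f$. For far $x,x'$,
$$\mathbb E[D(x)D(x')]=p^{-|P'(x)\cap P'(x')|}-1\le e^a\,1[P'(x)\cap P'(x')\ne\emptyset].$$
Thus $\mathbb E\|D\|_2^2\le e^a$, and by (T2),
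$$\mathbb E\langle D,D\rangle_{1/3}\le e^a\sum_{j\notin U}\mu(A_j)^{3/2}\le e^a\,t\,n^{-1/4}.$$
Put $k=(\ln n)/10$. Since $3^k\le n^{0.11}$,
$$\mathbb E\sum_{|J|<k}\widehat D(J)^2\le3^k\,\mathbb E\langle D,D\rangle_{1/3}\le e^an^{-1/10}.\tag{10}$$

We damp the remaining frequencies with the degree-$\lambda$ Chebyshev polynomial $\mathcal T_\lambda$. Define
$$\phi(u)=\mathcal T_\lambda\Big(\frac{d+k-2u}{d-k}\Big)\Big/\mathcal T_\lambda\Big(\frac{d+k}{d-k}\Big).$$
Then $\phi(0)=1$ and $|\phi|\le1$ on $[0,d]$. The denominator is at least $\frac12\big(\frac{\sqrt d+\sqrt k}{\sqrt d-\sqrt k}\big)^\lambda$. So for $u\in[k,d]$,
$$\phi(u)^2\le4e^{-4\lambda\sqrt{k/d}}\le4e^{-\Lambda/20}.\tag{11}$$

Let $N$ be the cube Laplacian,
$$NG(x)=\tfrac12\sum_{j=1}^d\big(G(x)-G(x^{\oplus j})\big),$$
where $x^{\oplus j}$ is $x$ with bit $j$ flipped. It has eigenvalue $|J|$ on $x^J$.

Since $\phi$ has degree $\lambda$, the function $\phi(N)F$ is supported within distance $\lambda$ of $A$. It therefore vanishes on $C_\Pi$. As $\phi(N)1=1$,
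$$\mu(C_\Pi)\le\|\phi(N)(F-1)\|_2^2\le2\|\phi(N)D\|_2^2+2\|f-1\|_2^2.$$
By (10), (11) and $\Lambda\le2\ln n$,
$$\mathbb E\mu(C_\Pi)\le2e^an^{-1/10}+8e^{a-\Lambda/20}+\frac2n\le12e^{a-\Lambda/20}.$$
This holds for every $Y$. Markov's inequality and (9) give $\Lambda/20-a-\ln24\le8b$, so $b=\Omega(\Lambda)$. Theorem 2 follows. ∎

## 6. Limits of the bounds

For $\gamma\le2$, the dimension reduction of [KOR00] turns the problem of Theorem 1 into one with $2^{O(\Lambda)}$ queries and $O(n\Lambda)$ input bits. When the space exceeds that input size by at least a constant factor, Theorem 1 has the form
$$t=\Omega\left(\frac{\log(\text{number of queries})}{\log(\text{space}/\text{input size})}\right).$$
This is the highest order of lower bound known for any explicit static problem in this space regime [Lar12]. Theorem 1 attains it for every $\varepsilon\in[0,1]$ and every $\delta\in[0,1/3]$.

We do not pass that general barrier. Our bounds are $\omega(d)$ only when the raw points are stored and the index has $o(nd)$ bits. An $\omega(d)$ bound for unrestricted linear space remains open.
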